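# Topologically equivalent holomorphic foliations of $(\mathbb C^2,0)$ are equisingular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topologically equivalent germs of singular holomorphic foliations in the plane have isomorphic reductions of singularities and equisingular sets of formal separatrices. No hypothesis is made on the foliations or on the homeomorphism. In particular, the algebraic multiplicity is a topological invariant, as conjectured by Mattei.

## 1. Introduction

Let $\mathcal F$ be the germ of foliation defined by a holomorphic vector field with an isolated zero at $0\in\mathbb C^2$. Its *algebraic multiplicity* $\nu(\mathcal F)$ is the order of that zero. A *topological equivalence* between two such germs is a germ of homeomorphism of $(\mathbb C^2,0)$ taking leaves to leaves. A *separatrix* is an irreducible formal invariant curve, convergent or not.

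A *reduction* is a composition of blow-ups after which all singular points are reduced, and the dicritical components of the exceptional divisor $E$ are pairwise disjoint and everywhere transverse to the foliation. A saddle-node of the reduction, of Milnor number $k+1$, has a convergent strong separatrix and a possibly divergent weak one. It is *tangent* if its weak separatrix lies in $E$.

If $D$ is a component of $E$ or a separatrix, let $\kappa(D)$ be the sum of the numbers $k$ over the saddle-nodes whose weak separatrix lies in $D$. This does not depend on the reduction.

**Theorem.** *Let $h$ be a topological equivalence between $\mathcal F$ and $\mathcal F'$.*

1. *The map $C\mapsto h(C)$ on convergent separatrices extends to a bijection between all formal separatrices. It preserves Puiseux pairs, pairwise intersection numbers and $\kappa$.*
2. *There is an isomorphism between the dual graphs of the minimal reductions which preserves self-intersections, dicritical components, $\kappa$, and incidence with corresponding separatrices.*

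A *curvette* of $D\subset E$ is a germ transverse to $D$ at a general point. Let $m_D$ be the multiplicity of its image at $0$. Genzmer's formula ([Ge]; see [MoR, §3]) reads
$$\nu(\mathcal F)+1=\sum_{C\ \mathrm{isolated}}\nu(C)+\sum_{D\ \mathrm{dicritical}}(2-\operatorname{val}D)\,m_D+\sum_{D\subset E}\kappa(D)\,m_D. \tag{1.1}$$
Here a separatrix is isolated if it meets no dicritical component, and $\operatorname{val}D$ is the valence in the dual graph of $E$. The last sum is the *tangency excess*. The foliation is of *second type* when it vanishes.

**Corollary.** *The algebraic multiplicity, the tangency excess and the property of being of second type are topological invariants.*

**Previous results.**

- Camacho, Lins Neto and Sad [CLS] proved the Theorem when the reduction has no saddle-nodes.
- Equisingularity was known when both foliations are of second type and all their separatrices converge [MS, MoR].
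- Rosas proved the invariance of $\nu$ under equivalences that are differentiable at $0$ together with their inverses [R1], and under bi-Lipschitz equivalences [R2].
- For $C^\infty$ equivalences, Mol and Rosas [MoR] matched the formal separatrices and proved equisingularity for foliations of second type.
- Câmara, Reis and Sampaio [CRS] proved the invariance of $\nu$ for further classes of foliations.

The general statements are recorded as open in [MoR] and [CRS].

**Method.** Rosas [R3] detected the nodes of the reduction by attaching to them real invariant sets that behave like curves. We attach to each saddle-node real surfaces swept out by leafwise paths tending to $0$. They have the knot type of the weak separatrix, even when it diverges, or of a curvette of the component containing it.

The main step (§§4–5) shows that $h$ respects these paths up to leafwise homotopy. They are recognized by a parabolic monodromy: along a loop of such paths, the leaf is shifted towards the end on one side and away from it on the other.

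We use blocks and dead branches in the manner of Marín and Mattei [MM]. We do not use incompressibility of leaves, which can fail in the presence of saddle-nodes [Te].

## 2. Rays and cones

Fix a small ball $\mathbb B$, with concentric balls $B_\varepsilon$. Paths and their homotopies lie in leaves. A *leaf cover* $L$ is the universal cover of a leaf in some open set, by default a ball slightly larger than $\mathbb B$. It is homeomorphic to a plane. We write $L\cap N$ for the preimage of a set $N$, and $\alpha\cdot\beta$ for mod 2 intersection numbers in $L$. We use three facts.

**(M)** If $N$ is a ball, or a set $\{|f|<\delta\}$ in a ball with $f$ holomorphic, the components of $L\cap N$ are simply connected. This is the maximum principle.

**(H)** The space $\mathcal M$ of leafwise homotopy classes of paths in $\mathbb B\setminus0$ is a Hausdorff manifold [Il]. The initial point map is a submersion whose fibres are leaf covers. Thus a compact disc in a leaf cover continues to embedded discs in nearby leaf covers.

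**(F)** A surjective submersion of Hausdorff manifolds with contractible fibres is a Serre fibration [We, Lemma 2.2]. Hence maps from CW complexes to its base lift, uniquely up to fibrewise homotopy.

A *ray* is a path $[0,\infty)\to\mathbb B\setminus0$ tending to $0$. Families of rays are continuous and tend to $0$ locally uniformly. We freely discard initial segments.

Two rays in $L$ have the *same end* if, for every $\varepsilon$, their tails lie in one component of $L\cap B_\varepsilon$. Their projections are then *asymptotic*, and the class of a path in $L$ joining their initial points is a *bridge*. By (M), these notions do not depend on the ball. They are preserved by $h$.

Suppose that $r,r'$ have the same end and lie, with their bridge $\beta$, in a ball $B$. Let $K$ be a compact path in $L$ with endpoints outside $B$, missing the endpoints of $\beta$. Joining $r$ to $r'$ far out and applying (M) gives
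$$K\cdot r+K\cdot r'=K\cdot\beta. \tag{2.1}$$

A *cone* is an injective family of rays $R:P\times[0,\infty)\to\mathbb B\setminus0$, where $P$ is a finite union of circles.

**Proposition 1.** *Let $R_0,R_1$ be cones over $P$, with images $\mathcal C_0,\mathcal C_1$, whose rays are asymptotic through bridges depending continuously on $s\in P$. Assume that*

*(a) every point has a plaque containing only finitely many points $R_1(s,0)$;*

*(b) distinct lifts of rays of $R_1$ to a leaf cover have distinct ends.*

*Let $Q$ be $\{0\}$ or a convergent separatrix disjoint from the cones. Suppose each germ $(\mathbb C^2,\mathcal C_i\cup Q)$ is homeomorphic to that of an analytic curve, with link group $\Gamma_i$. Then each of $\Gamma_0,\Gamma_1$ is a quotient of the other.*

*Proof.* Choose a continuous $\varepsilon(t)\searrow0$ with $R_i(P\times[t,\infty))\subset B_{\varepsilon(t)}$. Apply (F) to the map $(\varepsilon,[\beta])\mapsto(\varepsilon,\beta(0))$, defined for $\beta\subset B_\varepsilon$. We obtain a leafwise homotopy $\Phi(s,u,t)\in B_{\varepsilon(t)}$, $0\le u\le1$, from $R_0$ to $R_1$.

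A *strip* is a lift $A$ of some $\Phi(s,\cdot,\cdot)$ to $L$. Its edges $A_0,A_1$ lie over $\mathcal C_0,\mathcal C_1$. A compact subset of $L$ meets strips only at bounded $t$, so by (a) it meets finitely many.

Choose $\varepsilon_0>\varepsilon_1>\varepsilon_2$ such that $B_{\varepsilon_0}$ misses $\Phi(\cdot,\cdot,0)$ and
$$\Phi(s,u,t)\in B_{\varepsilon_{i+1}}\ \Longrightarrow\ \Phi(s,[0,1],[t,\infty))\subset B_{\varepsilon_i}\qquad(i=0,1).$$

*Matching points.* Let $p\notin A_0$ and $p'\notin A_1$ lie in one component of $L\cap B_{\varepsilon_0}$, and join them there by a path $\beta$. Let $I_A(p,p')$ be the mod 2 intersection number, in $L\times[0,1]$, of $\{(A(u,t),u)\}$ with $\{(\beta(u),u)\}$. It changes exactly when $p$ crosses $A_0$ or $p'$ crosses $A_1$, and it vanishes if $\beta$ misses $A$.

Say that $p\notin\mathcal C_0$ and $p'\notin\mathcal C_1$ *match* if $I_A(p,p')=0$ for every strip. This condition is open in $\mathcal M$. Indeed, if $\beta_n\to\beta$ have odd intersection with strips $A^n$, the parameters of the intersection points subconverge, and the limit strip has odd intersection with $\beta$.

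Let $p\in B_{\varepsilon_2}\setminus\mathcal C_0$, $p\neq 0$, and let $\Omega_i$ be its component in $L\cap B_{\varepsilon_i}$. The set $\Omega_0\cap\mathcal C_1$ is a locally finite union of disjoint proper lines. Each one that meets $\Omega_1$ is a tail $\ell_A$ of an edge $A_1$. We claim that $p$ matches a point of $\Omega_1$.

Move $p$ slightly off $\mathcal C_1$, and let $\mathcal A$ be the finite set of strips with $I_A(p,p)=1$. These strips contain $p$, so their ends lie in $\Omega_1$. Take $A\in\mathcal A$ and another strip $A'$ with $A'_1$ meeting $\Omega_1$. Let $x,x'$ be points far out on $\ell_A,\ell_{A'}$. Go from $p$ across $A$ until first meeting $A_0\cup A_0'$, and follow that edge to its end. By (b), this shows that
$$I_{A'}(p,x)=0\quad\text{or}\quad I_A(p,x')=0.$$
Now $I_{A'}(p,x)$ differs from $I_{A'}(p,p)$ exactly when $\ell_{A'}$ separates $p$ from $\ell_A$, and symmetrically. Two consequences follow:

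- If $A'\in\mathcal A$, one of the two tails separates $p$ from the other.
- If $\ell_{A'}$ separates $p$ from $\ell_A$, then $I_A(p,x')=1$, so $A'\in\mathcal A$.

Thus the tails of $\mathcal A$ are nested, and they are exactly the lines separating $p$ from a point of $\Omega_1$ just beyond the last of them. That point matches $p$. If $\mathcal A$ is empty, $p$ matches itself.

*Maps between the complements.* All points of $\Omega_1$ matching $p$ lie in one component $O_p$ of $\Omega_0\setminus\mathcal C_1$. This component is an open disc, all of whose points match $p$. The union of the $O_p$ is open in $\mathcal M$. By (F), there is a continuous choice $F(p)\in O_p$. Since it moves points in their leaves, it gives a map
$$F:B_{\varepsilon_2}\setminus(\mathcal C_0\cup Q)\to B_{\varepsilon_0}\setminus(\mathcal C_1\cup Q).$$

Construct $G$ in the same way with the cones exchanged, and then construct $F$ with much smaller radii. Both $p$ and $GF(p)$ lie in the disc used to define $G$ at $F(p)$. By (F), $GF$ is homotopic to the inclusion. Using nested conical neighbourhoods, we see that $G$ induces an epimorphism $\Gamma_1\to\Gamma_0$. The argument is symmetric. ∎

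## 3. Nodal rays

### 3.1. Blocks

The map $h$ takes convergent separatrices to convergent separatrices [CLS]. Choose a nonempty finite union $S$ of them such that $S$ and $S'=h(S)$ contain all isolated convergent separatrices of $\mathcal F$ and $\mathcal F'$. Choose reductions, with at least one blow-up, in which all their components pass through singular points. Everything in §§3–4 applies to both foliations.

Put $Z=E\cup S$. Let $f$ be an equation of $S$, and put $N_\delta=\{0<|f|<\delta\}\cap\mathbb B$. From now on, paths avoid $Z$. A family of sets *tends to $Z$* if $\sup|f|\to0$ on them. A construction *stays near $Z$* if its output tends to $Z$ whenever its input does.

Replacing balls by the sets $N_\delta$ defines the *$Z$-end* of a path tending to $Z$. Since $S$ is transverse to the spheres, paths near $Z$ can be pushed along the leaves into any given ball, staying near $Z$. Hence two rays have the same $Z$-end exactly when they have the same end. Also, (2.1) holds for $Z$-ends.

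At a nondegenerate singular point, suitable coordinates give the vector field
$$x\partial_x+y(\lambda+O(xy))\partial_y .$$
We call the point a *saddle* if $\lambda\notin[0,\infty)$, including nonreal $\lambda$. Otherwise it is a node, and we take linearizing coordinates.

Cut a neighbourhood of $Z$ into *blocks* as follows. Take small closed bidiscs around the singular points of $Z$ and of the foliation. What remains of a component $D$ of $Z$ is a bordered surface $D^\circ$. If $D$ is invariant, the disc bundle over $D^\circ$, with fibres transverse to the leaves, is a *regular block*. It meets the bidiscs along *walls* of the form $\{|x|=\mathrm{const}\}$. For $D\subset S$ it is an annular *collar* reaching $\partial\mathbb B$.

A *cap* is either the bidisc of a node, or a neighbourhood of a dicritical component together with its bidiscs. In a cap, a leaf stays at positive distance from $Z$ on the walls. If it meets a wall near $Z$, it meets no other wall.

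### 3.2. Saddle-nodes

We recall the sectorial normalization of Hukuhara, Kimura and Matuda, in the form given by Martinet and Ramis [MR]. The strong separatrix is $x=0$, and its holonomy is parabolic and not the identity. The weak separatrix is $y=0$ if it converges. The block is $\{|x|\le\epsilon,|y|\le1\}$. It has the *strong wall* $|y|=1$ and, in the convergent case, the *weak wall* $|x|=\epsilon$.

Put $w=1/(kx^k)-\mu\log x$, where $\mu$ is the formal invariant. For $j\in\mathbb Z/k$, there are sectors
$$V_j^\pm=\{|\arg w\mp\pi/2|<5\pi/6\}$$
in the $x$-disc, with a branch of $w$ chosen for each $j$. Over them, for $|y|\le3$, there are first integrals
$$H_j^\pm=Y_j^\pm e^{w},\qquad Y_j^\pm=y+O(x),$$
with the following properties.

- Around the *nodal direction* $\arg w=0$, the difference $H_j^+-H_j^-$ is constant. We write $c_j=H_j^++a_j=H_j^-+b_j$.
- Around the *saddle direction* $\arg w=\pi$, we have $H_{j+1}^-=\phi_j(H_j^+)$ for a germ of biholomorphism $\phi_j$ of $(\mathbb C,0)$.
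- The weak separatrix converges if and only if $a_j=b_j$ for all $j$. We then take $a_j=b_j=0$, and it is the level $c_j=0$.

The $j$-th *sheet* is the set of values of $c_j$: it is $\mathbb C$ in the divergent case, and we take $\mathbb C^*$ in the convergent case. For $c$ in a sheet, the *nodal ray* $r_c$ is the lift of the positive $w$-axis to the level $c_j=c$.

In the divergent case, the values $a_j,b_j$ are *special*. The levels $c_j=a_j$ and $c_{j+1}=b_{j+1}$ continue each other, so their rays are asymptotic. Since some $a_j\ne b_j$, these identifications group the special values into finite *chains* of distinct parameters in consecutive sheets. A non-special value is a chain by itself.

### 3.3. Routes

The next lemma adapts the proof of the separatrix theorem by negative definiteness [CS, To].

**Lemma 2.** *Let $y$ be a coordinate on a transversal to an invariant component $D$ of $Z$, and let $M>0$. There is a continuous family of paths from the point $y=e^\zeta$ to $\partial\mathbb B$, defined for $|\operatorname{Im}\zeta|\le M$ and $\operatorname{Re}\zeta\ll0$, which tends to $Z$ as $\operatorname{Re}\zeta\to-\infty$.*

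*The paths follow a fixed sequence of distinct blocks, called the* route *from $D$, and cross each of its walls once. They enter no cap and have bounded length in regular blocks. They cross saddle-nodes only from the weak wall to the strong wall, within $\operatorname{Re}w<0$. If $D\subset E$, they end along a separatrix that is not weak.*

*Such paths also exist starting into a saddle-node from its weak wall.*

*Proof.* Give $D$ the weight $1$. Across a saddle at which $\{y=0\}$ has weight $\rho$, give $\{x=0\}$ the weight $\rho'=-\lambda\rho$. Let $\mathcal D$ be the set of components reached through saddles using only weights with positive real part.

Some member of $\mathcal D$ lies in $S$ or contains a weak separatrix. Suppose not, and multiply the Camacho–Sad formula for $D_1\in\mathcal D$ by its weight. A saddle contributes minus the weight of the neighbour, a node contributes a positive multiple of $\rho_{D_1}$, and a strong separatrix contributes zero. Hence
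$$\Delta=\sum_{D_1\in\mathcal D}(\operatorname{Re}\rho_{D_1})D_1$$
satisfies $\Delta\cdot D_1\ge0$ for all $D_1\in\mathcal D$. This contradicts $\Delta^2<0$.

Go to such a member. If it lies in $S$, follow its collar radially. Otherwise cross the saddle-node and start again from its strong separatrix. We never cross back and the dual graph is a tree, so this terminates.

To construct the paths, suppose we have reached a component of weight $\rho$ with $\log y=-\tau/\rho+O(1)$, where $\tau\to+\infty$. Lifting a bounded path in its regular block preserves this form.

At a saddle, follow the real flow of the vector field multiplied by $-1/\rho'$. Since $xy$ remains exponentially small in $\tau$,
$$\log x=-t/\rho'+O(1),\qquad \log y=(t-\tau)/\rho+O(1).$$
We reach the other wall transversally at $t=\tau+O(1)$, with the required form.

At a saddle-node, start over a saddle direction and follow $w=w_0-t/\rho$. Again $\log y=(t-\tau)/\rho+O(1)$, and both moduli are monotone if the bidisc is small. We reach the strong wall with $\log x=-\frac1k\log\tau+O(1)$. This is the required form for weight $1$, with a new $\tau$. ∎

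### 3.4. Spokes and cuts

Fix a sheet and a small $x$ with $|\arg w|\le5\pi/4$. The *spoke* through $(x,1)$ is the following ray. It starts on $\partial\mathbb B$ and runs backwards along the path of Lemma 2 to $(x,1)$. It then follows the level $c=c_j(x,1)$ to the positive $w$-axis: first vertically from $w$ to $\bar w$ if $|\arg w|>\pi$, then along a circle. Finally it continues as $r_c$.

The part in the saddle-node is defined because $\operatorname{Re}w$ does not decrease along it. Spokes depend continuously on $x$ and tend to $Z$ as $x\to0$.

We have $H_j^\pm(x,1)=e^{w+O(x)}$. So, for $c\ne a_j$, the determinations of $\log(c-a_j)$ with large positive imaginary part give spokes $\Lambda_n(c)$, $n\gg0$, ending along $r_c$. For $c\ne b_j$, those of $\log(c-b_j)$ with large negative imaginary part give spokes $\Lambda_n(c)$, $n\ll0$. Two properties follow.

**(S1)** For large $|n|$, these spokes continue along any given compact path of non-special values. They tend to $Z$ uniformly as $|n|\to\infty$.

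**(S2)** For large $|c|$, the determinations of $\log c$ give spokes $\Lambda_n(c)$ for *all* $n\in\mathbb Z$. They tend to $Z$, uniformly in $n$, as $|c|\to\infty$. One turn of $c$ around a large circle carries $\Lambda_n$ to $\Lambda_{n+1}$.

The *cut* $K_{m,n}(c)$ goes in along $\Lambda_{-m}(c)$, along $r_c$, and out along $\Lambda_n(c)$. For special $c$, use $\Lambda_{-m}$ for the first member of its chain and $\Lambda_n$ for the last, and join them through the common levels by arcs with $|w|\to\infty$. Write $K_n=K_{n,n}$.

Cuts tend to $Z$ as $m,n\to\infty$. Their parts along routes miss the tails of all nodal rays. Hence, for large $m,n$,
$$K_{m,n}(c)\cdot r_c=1. \tag{3.1}$$

**Lemma 3.** *(a) Lifts of nodal rays with the same end are equal or are joined through the common levels of one chain. In particular, a bridge from a given ray to a given nodal ray is unique.*

*(b) Let $\sigma_s$ be a family of rays parametrized by a manifold, with $\sigma_{s_0}$ asymptotic to a non-special $r_{c_0}$. For $s$ near $s_0$, the ray $\sigma_s$ is asymptotic to some $r_{c(s)}$, with $c(s)$ and the bridge continuous.*

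*Proof.* (a) For large $n$, the cut $K_n$ of the first ray misses the bridge. By (2.1) and (3.1), the second ray meets $K_n$, necessarily far out. The only tails of nodal rays that $K_n$ meets are those of its chain.

(b) The initial points of the $r_c$ form a transversal, so holonomy continues the bridge and defines $c(s)$. Restrict $s$ to a small compact connected neighbourhood. For large $n$, the cuts $K_n(c(s))$ miss the continued bridges. Thus $K_n(c(s))\cdot\sigma_s$ is constant in $s$, and equals $1$. So $\sigma_s$ and $r_{c(s)}$ are joined by paths tending to $Z$, and they have the same end. ∎

## 4. Walls and ends

### 4.1. Thick blocks

Near $Z$, a real flow as in Lemma 2 identifies a saddle block with the product of either wall by an interval. The same holds for an annular regular block. A *neck* is a possibly empty string of such blocks. It identifies its two end walls near $Z$.

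We absorb dead branches as usual. Suppose a regular block lies over a disc with at most one cone point and is attached to a saddle. Near $Z$, the union of these two blocks is foliated by discs, so the holonomy of the next wall has finite order $n$. Coning the discs identifies the union with $(\overline{\mathbb D}\times\mathbb D^*)/\mathbb Z_n$. We add it to the next regular block, as a disc with a cone point of order $n\ge1$, and repeat.

By Lemma 2, no base becomes closed. Each resulting regular block is of one of three kinds:

- an annular block or collar without cone points;
- a *disc block*, over a disc with at most one cone point;
- a *thick block*, whose base is a hyperbolic orbifold or a disc with two cone points of order $2$.

By Lemma 2 again, the wall of a disc block, if any, is a weak wall.

Write each thick base $D^\circ$ as the mapping cylinder of a map from its boundary to a graph containing the cone points. Choose the graph so that its preimage in the orbifold universal cover $\widetilde D^\circ$ is a tree without terminal vertices. The retraction $\operatorname{pr}$ onto this tree is injective on each boundary line.

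Let $U$ be a neighbourhood of $Z$ in $\mathbb B$, with $Z$ removed, small enough for the constructions below. In each thick block, take $U$ to be the union of the leafwise lifts of the fibres of $\operatorname{pr}$ through a thin punctured disc bundle over the graph.

In this section, $L$ is a leaf cover for $U$. A *piece* is a component of the preimage of a block. A *line* is a component of the preimage of a wall.

**Lemma 4.** *A line is a properly embedded copy of $\mathbb R$ unless it encloses a single piece of a disc block. A piece of a thick block develops injectively onto $\operatorname{pr}^{-1}(T)\subset\widetilde D^\circ$ for some subtree $T$. In particular, its boundary lines lie over distinct boundary lines of $\widetilde D^\circ$.*

*Proof.* Strong walls carry no closed lines, since their holonomy is parabolic. By the minimum principle, no compact piece in a bidisc has its whole boundary on one wall. So saddle-node blocks have no compact pieces.

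Take an innermost closed line contradicting the first assertion. The adjacent piece inside it is compact. If that piece had another boundary circle, it would adjoin a disc block, and so lie in a saddle-node block. Hence it is a disc. It therefore lies in a regular block and finitely covers the base, which forces a disc block. This is a contradiction.

Thick pieces are thus simply connected and develop into $\widetilde D^\circ$. They are unions of fibres of $\operatorname{pr}$. The remaining assertions follow because a locally injective map from a connected graph to a tree is injective. ∎

In each thick base choose finitely many interior closed curves, missing the absorbed discs, whose lifts to $\widetilde D^\circ$ are embedded lines with these properties:

**(W1)** Each side of each lift contains lifts of every boundary component.

**(W2)** Any two boundary lines are separated by a lift.

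**(W3)** An end of $\widetilde D^\circ$ that is not an end of a boundary line is separated from any given point by infinitely many lifts.

In the hyperbolic case, project a filling system of closed geodesics from a finite manifold cover with geodesic boundary, and perturb it off the cone points. In the other case, take a parallel of the boundary. The disc bundles over these curves are immersed *interior walls*. Their lines are defined by pulling back the immersion. Each is properly embedded in $L$, though different ones may cross.

### 4.2. Good walls

A side of a wall between blocks is *closed* if it leads through a neck into a cap, into a disc block, or into a saddle-node by its strong wall. All other sides are *open*, including both sides of interior walls. A wall is *good* if both its sides are open.

**Lemma 5.** *From each point $p$ of a wall in $U$, an* exit path *starts into each open side and leaves every compact subset of $U$. Its lift never returns to the line through $p$. These paths meet a bounded number of lines and have bounded length in regular blocks.*

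*For every $\delta$ there is $\delta'$ such that exit paths meeting $N_{\delta'}$ lie in $N_\delta$. Those not contained in $N_\delta$ have bounded length.*

*Proof.* For an interior wall, use (W1) to go, on the given side, to the boundary component through which the route from this block leaves.

For any other wall, first cross the neck. We reach a collar, a weak wall or a thick block. In the last case, cross the block to a lift of the boundary component through which its route leaves, choosing a lift different from the line of entry.

In every case, continue by Lemma 2 with $|\operatorname{Im}\zeta|\le\pi$, and stop on leaving $U$. Routes cross each wall once, so the lift never returns.

The paths used in the bases can be chosen in compact families. Hence the exit paths tend to $Z$ when $p$ does. When $p$ stays away from $Z$, they stay in a compact family of paths avoiding $Z$. This gives the bounds. ∎

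The Jordan curve theorem now gives a barrier principle.

**(B)** Suppose a path $\beta$ joins two points of a line $\ell$ and visits only open sides of $\ell$. From each point of the segment of $\ell$ subtended by $\beta$, some exit path meets $\beta$. In particular, this segment tends to $Z$ when $\beta$ does.

**Lemma 6.** *Let $W$ be a good wall. There is $\delta>0$ with the following property. For a continuous family of finite leafwise trees $T_s\to N_\delta$, $s\in[0,1]$, with marked points off $W$, the number of lines of $W$ inducing a given nontrivial partition of the lifted marked points is finite and independent of $s$.*

*Proof.* Finiteness follows from local finiteness of the lines. Take $N_{2\delta_1}\subset U$, and choose $\delta$ so that exit paths meeting $N_\delta$ lie in $N_{\delta_1}$.

The trees stay in a compact set disjoint from $Z$. By (B) and Lemma 5, every point of a segment subtended by $T_s$ is joined to $T_s$ by a path of bounded length in a fixed compact subset of $N_{2\delta_1}$.

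By (M) and (H), for $s$ near $s_0$, the tree and all these segments lie in the continuation of one compact disc in the leaf cover at $s_0$. Take its boundary transverse to $W$. The arcs cut on this disc by $W$ vary continuously. Two intersection points of $T_s$ with $W$ belong to the same line exactly when they belong to the same arc. The number in question is therefore locally constant. ∎

A $Z$-end $\xi$ determines nested components $\Omega_\delta$ of $L\cap N_\delta$. A line *adheres* to $\xi$ if it meets every $\Omega_\delta$. Otherwise $\xi$ lies on a definite side of it.

**Lemma 7.** *If a line $\ell$ of a good wall adheres to $\xi$, then a half-line $\ell^+$ has $Z$-end $\xi$, and $\ell\cap\Omega_\delta\subset\ell^+$ for small $\delta$. Only finitely many lines of good walls adhere to $\xi$.*

*Proof.* The first assertion follows by applying (B) to paths in $\Omega_\delta$.

Given finitely many adhering lines, choose a compact connected set meeting them all and containing the initial point of $\ell^+$. For $p$ far out on $\ell^+$, the union of the two exit paths from $p$ misses this set and separates it from $\xi$. It therefore meets all the given lines. Lemma 5 bounds their number. ∎

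### 4.3. Recognizing nodal ends

**Proposition 8.** *Suppose no line of a good wall adheres to the $Z$-end $\xi$, and only finitely many such lines separate a given point from $\xi$. Then $\xi$ is the end of a nodal ray or of a path in a cap.*

*Proof.* *Step 1: paths in a saddle-node block.* Between crossings of saddle directions, a path stays on a level of one $c_j$. At a crossing near $Z$, the first integral $H=Ye^w$ is small.

Consider a path tending to $Z$ along which a continuous determination of $\arg x$ is bounded. Either it eventually stays in one sector $|\arg w|\le\pi$, on one level, or it recrosses one lifted saddle direction at arbitrarily late times. In the latter case the value of $H$ there is always the same, because the transition maps are injective. That value must be zero, so the path lies on the levels of a special chain. In both cases, circular arcs in the $w$-plane show that it has the end of a nodal ray.

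If the weak separatrix diverges, every path tending to $Z$ has bounded $\arg x$. Indeed, its tail cannot traverse a sector with $a_j\ne b_j$.

If the weak separatrix converges, consider a path near $Z$ starting on the weak wall or over a saddle direction. Then $H$ is small all along it. Levels with small $H$ lie entirely near $Z$. They are graphs over sectorial domains $\operatorname{Re}w\ge\log|H|+O(1)$, which retract onto their arcs in $|x|=\epsilon$. So the path can be pushed into the weak wall, staying near $Z$.

*Step 2: adhering lines.* Suppose some line $\ell$ adheres to $\xi$. Its wall has a closed side. If that side led to a cap or a disc block, the holonomy would be topologically conjugate to a rotation, and $\ell$ could not accumulate on $Z$.

So a neck identifies the wall with a strong wall. By the Leau–Fatou flower theorem, a half-line of $\ell$ has $Z$-end $\xi$, and $\arg x$ is bounded along its image in the strong wall. Step 1 shows that $\xi$ is nodal.

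We may therefore assume that no line adheres to $\xi$. Let $r$ be a path with $Z$-end $\xi$, transverse to the walls.

*Step 3: avoiding thick blocks.* Cut $L$ along all boundary lines of thick pieces. Those separating $r(0)$ from $\xi$ are nested. If there were infinitely many, infinitely many thick pieces would lie between consecutive ones. By Lemma 4 and (W2), each would contain an interior line separating $r(0)$ from $\xi$, contrary to the hypothesis. Hence $r$ returns at arbitrarily late times to one component $\Pi$ of the cut surface.

Suppose $\Pi$ is thick. Choose $x_i=r(t_i)\in\Pi$ with $t_i\to\infty$. These points tend to $Z$, so they leave every compact subset of $\widetilde D^\circ$. We may assume that they converge to an end $\eta$ of $\widetilde D^\circ$. By Lemma 4, $\Pi$ contains the preimage of a ray of the tree leading to $\eta$.

If $\eta$ is not an end of a boundary line, (W3) gives infinitely many interior lines, each separating $x_0$ from almost all $x_i$. They separate $x_0$ from $\xi$, a contradiction.

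Otherwise a boundary line $\ell$ of $\Pi$ runs to $\eta$. Fix $i$, take $p$ far along $\ell$ towards $\eta$, and then take $i'$ very large. Join $x_i$ to $\ell$ by a fixed path in $\Pi$, and join $x_{i'}$ to $\ell$ by a path in $\Pi$ close to $\eta$. Together with $r[t_i,t_{i'}]$, these form a path subtending $p$. For large $i$ it stays on the side of $\Pi$, which is open.

The exit path from $p$ crosses $\Pi$ within bounded distance of $p$ and does not return to $\Pi$. By (B) it must therefore meet $r[t_i,t_{i'}]$. Letting $i\to\infty$, Lemma 5 shows that $\ell$ adheres to $\xi$, again a contradiction.

So $\Pi$ is not thick. Each excursion of $r$ out of $\Pi$ leaves and returns by one line, on an open side. By (B), we may replace these excursions by segments of lines. Now $r$ avoids the interiors of thick blocks.

*Step 4: reduction to one block.* Suppose $r$ does not eventually stay in a cap. Its late visits to caps then enter and leave by the same wall. Every other non-thick block has at most two walls. So a tail of $r$ lies in a finite string of consecutive blocks.

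If the string has more than one block, its two extreme blocks cannot both be saddle-nodes attached to the rest by their strong walls. Otherwise there would be no route from a regular block between them. Choose an extreme block that is not of this kind.

Excursions near $Z$ into this block can be pushed into its wall, staying near $Z$. For saddle-nodes this is Step 1. For saddles, annuli and collars, use the product structure. For caps, use radial paths. For disc blocks, the pieces are discs near $Z$.

Thus either $r$ eventually stays in this block, or we can shorten the string. By induction, we may assume that $r$ lies in one block.

This cannot be a disc block, whose pieces do not accumulate on $Z$. In a saddle, annulus or collar, $r$ could be pushed into a line, which would adhere to $\xi$. So the block is a cap or a saddle-node. In the latter case Step 1 shows that $\xi$ is nodal, since $r$ cannot be pushed into the weak wall. ∎

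## 5. Nodal rays are topological

**Proposition 9.** *If $c$ is not special, $h(r_c)$ is asymptotic to a nodal ray of $\mathcal F'$.*

*Proof.* Choose the balls so that $h(\overline{\mathbb B})\subset\mathbb B'$. Choose the walls and caps of $\mathcal F'$ inside a ball $B$ disjoint from $h(\partial\mathbb B)$. We apply §4 to $\mathcal F'$.

Lift a tail of $h(r_c)$ to a leaf cover $L$, and let $\xi$ be its end. Lift the images of the spokes along with it, and let $z_n$ be the initial point of $h(\Lambda_n(c))$. These points lie outside $B$. Each $\Omega_\delta$ contains $z_n$ for all large $|n|$.

Fix a good wall $W$. For its lines $\ell$, we have
$$\ell\text{ adheres to }\xi\iff \ell\text{ separates }z_{-m}\text{ from }z_n\text{ for all large }m,n. \tag{5.1}$$
Indeed, if $\ell$ adheres, then Lemma 7, (2.1) and (3.1) give
$$h(K_{m,n})\cdot\ell=h(K_{m,n})\cdot\ell^+=h(K_{m,n})\cdot h(r_c)=1.$$
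The converse holds because $h(K_{m,n})\subset\Omega_\delta$ for large $m,n$.

Suppose first that $|c|$ is large. By (S2), $z_n$ is defined for all $n$, so each line of $W$ induces a partition of $\mathbb Z$. Turn $c$ once around a circle, and apply Lemma 6 to the images of finitely many truncated spokes. The number of lines inducing a given nontrivial partition of a finite subset of $\mathbb Z$ is finite and invariant under translation. Exhausting $\mathbb Z$, we conclude that the set of nontrivial partitions of $\mathbb Z$ induced by lines is invariant under translation.

If a line adhered to $\xi$, its partition would have infinitely many distinct translates. By (5.1), all would come from lines adhering to $\xi$, contradicting Lemma 7. So no line adheres, and one part of each partition is finite.

Every nontrivial partition has a translate separating $0$ from $1$, and there are finitely many of those. The finite parts therefore have diameter at most some $d$. In particular:
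$$\text{no line of }W\text{ separates }\{z_m,z_{m'}\}\text{ from }\{z_n,z_{n'}\}\text{ if }|m-m'|,\,|n-n'|>d. \tag{5.2}$$

Now let $c$ be any non-special value. Join it to a large value by a path of non-special values. By (S1) and Lemma 6, (5.2) holds at $c$ for all indices of absolute value at least some $n_0$.

By (5.1), no line of $W$ adheres to $\xi$. By (5.2), a line separating $z_{n_0}$ from $\xi$ must separate $z_{n_0}$ from $z_{n_0+d+1}$. So there are finitely many such lines.

There are finitely many good walls, so Proposition 8 applies. If $\xi$ were the end of a path in a cap, $\Omega_\delta$ would lie in that cap for small $\delta$. This is impossible, since it contains points $z_n$. ∎

## 6. Matching the sheets

Call a sheet *divergent*, *transverse* or *tangent* according as its weak separatrix diverges, lies in $S$, or lies in $E$.

**Proposition 10.** *There is a type-preserving bijection between the sheets of $\mathcal F$ and those of $\mathcal F'$. For matched sheets, there is a homeomorphism $\theta$ between complements of finite sets such that $h(r_c)$ is asymptotic to $r'_{\theta(c)}$ through continuous bridges. Moreover:*

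1. *Transverse sheets with weak separatrix $C$ match those with weak separatrix $h(C)$.*
2. *On tangent sheets, $\theta$ takes loops essential in $\mathbb C^*$ to essential loops.*
3. *On divergent sheets, $\theta$ extends to a homeomorphism of $\mathbb C$, and the bridges extend continuously to bridges.*

*Proof.* Apply Proposition 9 to $h$ and $h^{-1}$. Discard the special parameters and those whose rays correspond to special rays. By Lemma 3(a), only finitely many are discarded, and we obtain a bijection $\theta$ on the rest. By Lemma 3(b), it is a homeomorphism with continuous bridges. It matches the sheets, since they remain connected.

Initial points of rays define a homomorphism from the first homology of a sheet to $H_1(\mathbb B\setminus S)$, the free abelian group on the meridians of $S$. The bridges show that $h$ and $\theta$ respect these homomorphisms. The image is:

- zero, for a divergent sheet;
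- generated by the meridian of the weak separatrix, for a transverse sheet;
- generated by a vector with all entries positive, for a tangent sheet.

In the transverse case $S$ has a second component, by Lemma 2. So the three types are distinguished, and (1) and (2) follow.

*Finite values go to finite values.* For divergent sheets, $\theta$ extends to a homeomorphism of Riemann spheres. Suppose that $\theta(c_*)=\infty$ with $c_*$ finite. Take a small disc $\Delta$ about $c_*$, and let $\Delta'\subset\mathbb C$ be the disc bounded by $\theta(\partial\Delta)$.

Map $\Delta$ by the initial points of the $h(r_c)$, and map $\Delta'$ by those of the $r'_{c'}$. Interpolate on an annulus using the bridges. This gives a map from a sphere to $\mathbb B'\setminus0$ whose compositions with local first integrals are local homeomorphisms. These charts make the sphere a Riemann surface whose cotangent bundle is the pullback of the conormal bundle of $\mathcal F'$. That bundle is trivialized by a defining $1$-form, a contradiction.

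*Extension of the bridges.* Let $c_*$ be a discarded parameter and $\Delta$ a small disc about it. Put $\sigma_c=h(r_c)$, and let $\beta_c$ be the bridge for $c\in\Delta^*=\Delta\setminus\{c_*\}$. We work in $\mathcal F'$, with rays and bridges in a small ball. The endpoints of the bridges stay outside some $N_\delta$.

The cut $K_n(\theta(c_*))$ continues to a path $K_n^c$ for $c$ close enough to $c_*$, depending on $n$. We claim that $K_n^c\cdot\beta_c=0$ for large $n$.

For $c\in\Delta^*$, continue the level $\theta(c)$ through the sectors of the chain of $\theta(c_*)$. The two *outer* spokes of the cut continue over all of $\Delta$. Between consecutive sectors, the first integral $H^+$ takes a small nonzero value. The level therefore meets $y=1$ near the saddle direction, and this point gives two *inner* spokes, one into each sector.

For small $\Delta$ and large $n$, these spokes and their continuations lie in $N_\delta$. So their intersection numbers with $\beta_c$ are constant under continuation in $\Delta^*$. All these numbers vanish:

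- For a fixed $c$ and large $n$, the outer spokes miss $\beta_c$.
- Turning $c$ many times around $c_*$, in the appropriate sense, carries an inner spoke to a spoke $\Lambda_{\pm m}$ with $m$ arbitrarily large. That spoke misses $\beta_c$.

By (M), $K_n^c$ is homotopic in $N_\delta$, with fixed endpoints, to the concatenation of all these spokes, truncated far out. This proves the claim.

By (2.1), the lift of $\sigma_c$ meets $K_n^c$. The meeting times are bounded as $c\to c_*$, so the bridges accumulate at some $\beta_*\in\mathcal M$. The holonomy continuation of $\beta_*$ agrees with $\beta_c$ on a nonempty open subset of a punctured disc. This subset is also closed, by (H). Hence $\beta_c\to\beta_*$, and $\beta_*$ does not depend on $n$.

The corresponding lift of $\sigma_{c_*}$ meets $K_n(\theta(c_*))$ for every large $n$. It therefore has the end of $r'_{\theta(c_*)}$. ∎

By Lemma 3(a), $\theta$ respects special values and chains. The sheets of a divergent saddle-node are connected to one another by chains. So divergent saddle-nodes correspond bijectively, with the same $k$.

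## 7. Proof of the Theorem

### 7.1. Cones for tangent sheets

In each tangent sheet of $\mathcal F$, take two disjoint circles centred at $0$ in the domain of $\theta$. In the matched sheet, take their images. The nodal rays over each of these curves form a cone.

These cones can be straightened to curvettes. A compactly supported isotopy of $\mathbb C^*$ makes two disjoint essential Jordan curves round. Apply it to the coordinate $c_j$, with a cutoff in $\arg w$. The cones become
$$\{w>0,\ |Y_j^+|=R_ie^{-w}\},\qquad i=1,2.$$
For each small $Y_j^+\ne0$, these are two points of the positive $w$-axis. Slide them to two fixed positions by a homeomorphism supported in the nodal sector and depending continuously on $Y_j^+$. The cones become two curvettes $\{x=x_i\}$ of the component containing the weak separatrix. We call these the *auxiliary branches* of the sheet.

### 7.2. Cones for divergent saddle-nodes

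In each sheet with $a_j\ne b_j$, choose a simple arc from $b_j$ to $a_j$. After identifying the members of each chain, these arcs form a circle, parametrized by $s$. For the matched saddle-node, use its image under $\theta$, which has the same form.

Let $s_i$ be a junction of two arcs. Its level is a graph tending to $0$ over the sector between their two nodal directions, slightly enlarged. Choose a continuous $\delta(t)\searrow0$ such that, for $|s-s_i|\le\delta(t)$, the level of $s$ is a graph with $|y|<1/2$ over the part $|x|\ge\epsilon e^{-t}$ of this sector.

Define an angle $\varphi(s,t)$ to be the nodal direction of the arc containing $s$ outside these intervals, and interpolate linearly inside them. Perturb it slightly so that each $\varphi(\cdot,t)$ is a homeomorphism of circles. Let $R(s,t)$ be the point of the level of $s$ over
$$x=\epsilon e^{-t+i\varphi(s,t)}.$$

This is a cone. Its rays are asymptotic to the nodal rays, through bridges that are continuous on each closed arc. Its image is a graph over the punctured $x$-disc. A homeomorphism preserving $x$ takes it to $\{y=0\}$. This branch has the same Puiseux pairs as the formal weak separatrix, and the same intersection numbers with branches not passing through the saddle-node.

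### 7.3. Comparing the branches

All these straightenings take place in saddle-node bidiscs and preserve the property of tending to $E$. They therefore define germs of homeomorphisms of $(\mathbb C^2,0)$ preserving every convergent separatrix.

Let $\mathcal B$ consist of all formal separatrices of $\mathcal F$ and all auxiliary branches. We have constructed a bijection $\mathcal B\to\mathcal B'$.

By Proposition 10, the image under $h$ of each cone is asymptotic to the matched cone through continuous bridges. At the junctions of arcs, the bridges agree by uniqueness. Hypothesis (a) of Proposition 1 holds because each parameter curve is a finite union of arcs embedded in sheets. Hypothesis (b) is Lemma 3(a).

Apply Proposition 1 to one cone, to two cones, or to a cone and a convergent separatrix. For convergent separatrices alone, use $h$ itself. We conclude that, for any one or two branches of $\mathcal B$, their link group and that of the matched branches are quotients of each other.

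An epimorphism of knot groups makes the Alexander polynomial of the target divide that of the source. So matched branches have the same Alexander polynomial, hence the same Puiseux pairs [Bu, Za].

For a two-component link with group $\Gamma$, the group $[\Gamma,\Gamma]/[\Gamma,[\Gamma,\Gamma]]$ is cyclic of order the linking number [Ch]. So pairwise intersection numbers agree.

Finally, $\kappa$ of a separatrix counts its sheets. This proves part (1).

### 7.4. Comparing the reductions

By the classical theory of equisingularity [Ca], the bijection $\mathcal B\to\mathcal B'$ induces an isomorphism between the trees of infinitely near points on these branches, preserving proximity.

Blowing up a point creates a dicritical component exactly when infinitely many of its immediate successors lie on separatrices. The two auxiliary branches of a tangent sheet separate exactly at the blow-up creating the component that contains its weak separatrix. Hence the isomorphism preserves dicritical components and $\kappa$.

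It remains to identify the centres of the minimal reduction. We claim that an infinitely near point $p$ is *not* a centre if and only if both of the following hold:

(i) No component created at or above $p$ is dicritical or has $\kappa>0$.

(ii) The union of the exceptional divisor and the strict transforms of all separatrices has normal crossings at $p$.

These conditions hold wherever the foliation is already reduced with respect to the divisor. Conversely, assume them. The germ at $p$ is then nondicritical and of second type, with one smooth separatrix or two smooth transverse ones.

In the first case, the germ is regular by (1.1), and (ii) gives the required position of the divisor.

In the second case, the divisor is invariant, $\nu=1$, and the linear part is diagonalizable. The ratio of eigenvalues is not a positive rational: by the Poincaré–Dulac theorem, the germ would otherwise be dicritical or have only one separatrix. So the singular point is reduced. This proves the claim.

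Conditions (i) and (ii) hold at points lying on no branch of $\mathcal B$. At the other points they are determined by the tree, its proximity relation, its branches and $\kappa$. The isomorphism therefore matches the centres of the two minimal reductions. Proximity among the centres determines the dual graph and its self-intersections, and incidence with separatrices is preserved. This proves part (2). ∎
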